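\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\Pr{{\mathcal P}}
\def\WW{{\mathcal W}}
\def\OO{{\mathcal O}}
\def\UU{{\mathcal U}}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Hyperbolic Trapping without a Gap]{Hyperbolic Trapping without
Exponential Decay for the Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\geq4$ we construct a $C^k$ metric on $\RR^{k+3}$, Euclidean outside a ball and smooth except at one point, whose trapped set is uniformly hyperbolic and whose resonances approach the real axis. Thus the spectral gap conjecture for hyperbolic trapping, and with it exponential local energy decay, fails in every finite order of differentiability.
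\end{abstract}
\maketitle

\section{Introduction}
This paper concerns linear waves on $(\RR^n,g)$, where the metric $g$ is Euclidean outside a ball. The resolvent $R_g(\lambda)=(-\Delta_g-\lambda^2)^{-1}$ continues meromorphically from $\Im\lambda>0$ across the positive real axis, as an operator $L^2_{\rm comp}\to L^2_{\rm loc}$. Its poles are the resonances. The trapped set $K\subset S^*\RR^n$ is the union of the bounded orbits of the geodesic flow. For a uniformly hyperbolic invariant set $\Lambda$ with unstable Jacobian $J^u$, we write $\Pr_\Lambda(s)$ for the topological pressure of $-s\log J^u$ on $\Lambda$.

Let $u$ solve
\begin{equation}\label{wave}
(\partial_t^2-\Delta_g)u=0,\qquad u|_{t=0}=0,\quad \partial_tu|_{t=0}=u_1\in C_c^\infty(\RR^n).
\end{equation}
For $\chi\in C_c^\infty(\RR^n)$, its {\it local energy} is
\[
E_\chi(t)=\tfrac12\big(\|\chi\partial_tu\|_{L^2}^2+\|\chi u\|_{H^1}^2\big).
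\]
In odd dimensions $E_\chi$ decays exponentially when no ray is trapped \cite{MRS}, while arbitrary trapping allows a logarithmic rate \cite{Bur}. Ikawa \cite{Ik} found exponential decay, with a loss of derivatives, outside well separated convex obstacles. For smooth metrics with $K$ hyperbolic and $\Pr_K(1/2)<0$, Nonnenmacher--Zworski \cite{NZ1} proved that a strip below the real axis contains only finitely many resonances. Under that hypothesis Christianson \cite{Ch} obtained polynomial decay, and the resolvent bounds of \cite{NZ2} improve this to exponential decay.

Zworski conjectured that hyperbolicity alone gives such a strip, with no condition on the pressure; see \cite[Conjecture 3]{Zw} and \cite[\S1.1]{BD}. In dimension two this was proved for convex cocompact hyperbolic surfaces by Bourgain--Dyatlov \cite{BD}, for convex obstacles satisfying the no-eclipse condition by Vacossin \cite{Va}, and for negatively curved asymptotically hyperbolic surfaces by Tao \cite{Ta}. In higher dimensions there are positive results for classes of real and complex hyperbolic quotients; see \cite{Co,Cu}.

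Our main result is that no finite degree of smoothness of the metric suffices for the conjecture to hold in all dimensions.

\begin{theorem}\label{T1}
Let $n\geq7$ be odd and let $s>1/2$. There is a metric $g$ of class $C^{n-3}$ on $\RR^n$, Euclidean outside a ball and $C^\infty$ away from one point $x_*$, with the following properties. The trapped set $K$ is compact and uniformly hyperbolic, and $\Pr_K(s)<0$. For some $u_1\in C_c^\infty(\RR^n\setminus\{x_*\})$ the solution of \eqref{wave} satisfies
\[
\limsup_{t\to\infty}e^{ct}E_\chi(t)=\infty\qquad\text{for all } c>0 \text{ and all }\chi\not\equiv0 .
\]
\end{theorem}

\begin{remark}
Since $s$ is arbitrarily close to $1/2$, these metrics miss the pressure condition by as little as we like. They are not $C^\infty$ at $x_*$, and the dimension grows with the number of derivatives. We do not settle the conjecture for $C^\infty$ metrics.
\end{remark}

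The obstruction lies at high frequency. Theorem \ref{T1} follows from the next statement.

\begin{theorem}\label{T2}
For every $n\geq7$ and $s>1/2$ there is a metric with the regularity and dynamical properties in Theorem \ref{T1} which has resonances $\lambda_j$ with
\[
\Re\lambda_j\to\infty,\qquad \Im\lambda_j\to0 .
\]
\end{theorem}

We begin with a smooth metric whose trapped set contains a solenoid with $\Pr(1/2)=0$. The last $l$ symbols of a trajectory in the solenoid determine its direction up to an error of about $\mu^{(n-2)l}$, for some $\mu<1$. For a large family of trajectories, the same symbols can be read from the position at a much coarser scale, about $\mu^l$. A perturbation which is small in $C^{n-3}$ can therefore merge exponentially many wavefronts into one, all in phase. This is the mechanism of Whitney's example \cite{Wh} for Sard's theorem. It produces slowly decaying waves, and the following general result turns these into resonances.

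\begin{theorem}\label{T3}
Let $\mathcal G$ be a $C^\infty$-compact family of smooth metrics on $\RR^n$, $n\geq3$, Euclidean outside a fixed ball. Let $O_1,O_2$ be open balls with disjoint closures, $k\geq1$, and $0<\gamma\leq1$. Suppose there are $c,R_0>0$ such that no smooth metric which equals some $g\in\mathcal G$ outside $O_1\cup O_2$, and is within $c$ of it in $C^k$, has a resonance in $\{\Re\lambda>R_0,\ \Im\lambda\geq-\gamma\}$. Then for some $N=N(n,k)$ the resolvent kernel satisfies
\[
|\nabla_x\nabla_yR_g(\lambda;x,y)|\leq C|\lambda|^N,\qquad g\in\mathcal G,\quad \Re\lambda\gg1,\quad|\Im\lambda|\leq\gamma/2,
\]
locally uniformly in $(x,y)\in O_1\times O_2$.
\end{theorem}

\begin{remark}
Several ideas are borrowed. The solenoid is a symplectic version of the fat solenoids of Tsujii \cite{Ts} (see also \cite{BB}), and we study it by the transversality method of \cite{Fa,Ts}. Coincidences among lengths of geodesics were used to produce resonances by Jakobson--Naud \cite{JN}. Complex analysis in a perturbation parameter appears in \cite{SWZ}, and our passage from real perturbations to absorption is modelled on Vesentini's theorem \cite{Ve}. Standard facts on hyperbolic sets are taken from \cite{Bow,KH}.
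\end{remark}

\section{Proof of Theorem \ref{T3}}
We need a quantitative case of the Bernstein--Siciak theorem on separately analytic functions \cite{Si}.

\begin{lemma}\label{cross}
Let $1<r'<r$. Suppose $F(t,\zeta)$ is holomorphic for $t$ in the unit polydisc of $\CC^2$ and $|\zeta|<r$. Assume that $\log|F|\leq A$ everywhere, that $\log|F|\geq-A$ for $|\zeta|\leq1$, and that $F\neq0$ for real $t$. Then
\[
|\partial_{t_1}\partial_{t_2}\log F(0,\zeta)|\leq C_{r,r'}A,\qquad|\zeta|\leq r'.
\]
\end{lemma}

\begin{proof}
We may assume $F(0,0)>0$. By the Borel--Carath\'eodory inequality, $|\log F|\leq CA$ when $|t_1|,|t_2|,|\zeta|\leq1/2$. So $\log F=\sum_jc_j(t)\zeta^j$ there, with $|c_j|\leq CA2^j$. Fix $r'<r_2<r_1<r$. For real $t$ the same inequality in $|\zeta|<r$ gives $|c_j(t)|\leq CAr_1^{-j}$. The two-constants theorem, applied in $t_1$ and then in $t_2$, gives $|c_j(t)|\leq CAr_2^{-j}$ on a complex neighbourhood of $0$ independent of $j$ and $A$. Sum the series and use Cauchy's inequality.
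\end{proof}

Let $h=1/\Re\lambda$, and let $P$ be $-h^2\Delta_g$ after complex scaling outside a large ball \cite{SZ}. The resonances in question correspond to the eigenvalues $h^2\lambda^2$ of $P$. The principal symbol of $P$ has nonpositive imaginary part and equals $1$ only on a compact set. As in \cite{Sj}, let $Q$ quantize a nonnegative compactly supported symbol which is positive on that set. Then $Q$ has trace norm $O(h^{-n})$, and by ellipticity $(P-iQ-h^2\lambda^2)^{-1}:L^2\to H^2_h$ is uniformly bounded for $h\lambda$ near $1$. The sharp G\aa rding inequality and elliptic regularity also give $\|(P-h^2\lambda^2)^{-1}\|_{L^2\to H_h^2}\leq C/h$ when $\Im\lambda\geq C_0$.

For $j=1,2$ let $B_j$ be a smooth field of real, $g$-symmetric, trace-free endomorphisms, supported in $O_j$, with $\|B_j\|_{C^k}\leq1$. Let $P(t)$ be the scaled operator of the metric $g\exp(h^2t_1B_1+h^2t_2B_2)$, which has the same volume form as $g$. It is holomorphic in $t$ and $P(t)-P=O(h^2):H^2_h\to L^2$, so both bounds above persist. Put
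\[
F(t,\lambda)=\det\big(I+iQ(P(t)-iQ-h^2\lambda^2)^{-1}\big).
\]
Then $\log|F|\leq Ch^{-n}$. Since $1/F=\det(I-iQ(P(t)-h^2\lambda^2)^{-1})$, we have $\log|F|\geq-Ch^{-n-1}$ for $\Im\lambda\geq C_0$. For real $t$, the hypothesis says that $F\neq0$ on the disc of radius $C_0+1+\gamma$ about $h^{-1}+i(C_0+1)$. By Lemma \ref{cross}, $\partial_{t_1}\partial_{t_2}\log F(0,\lambda)=O(h^{-n-1})$ when $\Re\lambda=h^{-1}$ and $|\Im\lambda|\leq\gamma/2$.

Write $P_j=\partial_{t_j}P(0)=h^4\dv(B_j\nabla\,\cdot\,)$, and let $R$ and $\widetilde R$ be the resolvents of $P$ and $P-iQ$ at $h^2\lambda^2$. As the supports are disjoint, $\partial_{t_1}\partial_{t_2}P=0$, so
\[
\partial_{t_1}\partial_{t_2}\log F(0,\lambda)=-\tr(P_1RP_2R)+\tr(P_1\widetilde RP_2\widetilde R).
\]
The last term is $O(h^\infty)$ by pseudolocality. Put $A(x,y)=\nabla_x\nabla_yR_g(\lambda;x,y)$. Integrating by parts and using $R_g(\lambda;x,y)=R_g(\lambda;y,x)$, we obtain
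\begin{equation}\label{square}
\Big|\iint\tr\big(B_1(x)A(x,y)B_2(y)A(x,y)^T\big)\,dx\,dy\Big|\leq Ch^{-n-5}\|B_1\|_{C^k}\|B_2\|_{C^k}.
\end{equation}

If $A$ is a nonzero complex matrix, there are vectors with $a^Ta=b^Tb=0$ and $a^TAb\neq0$, because such vectors span $\CC^n$. Taking $B_1=aa^T$ and $B_2=bb^T$ gives $\tr(B_1AB_2A^T)\neq0$. By bilinearity and compactness, there are always real trace-free symmetric $B_j$ of norm one with $|\tr(B_1AB_2A^T)|\geq c|A|^2$.

Finally let $d(x,y)$ be the smaller of $h$ and the distance to the boundary of $O_1\times O_2$. Choose a point maximizing $d^{n+k}|A|$, and let $d_*,A_*$ be the values of $d,|A|$ there. Then $|A|\leq CA_*$ on the ball of radius $d_*/2$ about this point. As a double one-form, $A$ solves the Helmholtz equation for the Hodge Laplacian in each variable. Interior estimates give $|\nabla A|\leq CA_*/d_*$ on a smaller ball. Testing \eqref{square} with bumps of radius $cd_*$ yields $A_*^2d_*^{2n}\leq Ch^{-n-5}d_*^{-2k}$. Thus $d^{n+k}|A|$ is polynomially bounded in $1/h$. \qed

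\section{Proof of Theorem \ref{T2}: the geometry}
Throughout this section $D=n-2\geq5$ and $k=D-1$. A {\it slab} is an embedded copy of $[0,1]\times\overline B^{\,n-1}$ in $\RR^n$.

\begin{definition}\label{coh}
A hyperbolic invariant set $\Lambda\subset S^*\RR^n$ is a {\it coherent horseshoe} with slab $S$ if the following hold.

(a) The geodesics of $\Lambda$ meet $S$ in pairwise disjoint arcs, which cross it transversally from bottom to top and avoid its side. The return map to the top face is conjugate to the full shift on a finite alphabet $\WW$.

(b) The return time from $x$ to $x'$ is $\ell_w+\psi(x')-\psi(x)$, where $w$ is the current symbol and $\psi$ is continuous.

(c) The weak unstable spaces over the top face lie in a contractible set of Lagrangian planes. Closing up their paths within this set assigns to each return a Maslov index $\nu_w$, depending only on $w$.

(d) There is a sequence $h\to0$ with $e^{i\ell_w/h}i^{-\nu_w}=1$ for all $w\in\WW$.

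We write $Z_\Lambda$ for the union of the arcs in (a).
\end{definition}

Such a set has local product structure, so it is locally maximal.

\begin{proposition}\label{geom}
Given $s>1/2$, there are a smooth metric $g_0$ on $\RR^n$, Euclidean outside a ball, a geodesic $\Gamma$, and a neighbourhood $\OO$ of a point $x_*\in\Gamma$, with the following properties.

{\rm(i)} Every metric which is sufficiently $C^2$-close to $g_0$ and equals $g_0$ outside $\OO$ has a hyperbolic trapped set with $\Pr_K(s)<0$.

{\rm(ii)} Let $g$ be a smooth metric of this kind with $g-g_0$ compactly supported in $\OO\setminus\Gamma$, and let $\epsilon_0>0$. Then there is a smooth metric $g'$ with $\|g'-g\|_{C^k}<\epsilon_0$ which has a coherent horseshoe $\Lambda$ with $\Pr_\Lambda(1/2)>-\epsilon_0$. Both $\supp(g'-g)$ and $Z_\Lambda$ are compact subsets of $(\OO\cap B(x_*,\epsilon_0))\setminus\Gamma$.
\end{proposition}

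The metric $g_0$ depends on several parameters. We first take $M$ large. We then take $\kappa$, the width of the bump $\omega$, and the range of $t$ small, then $\eps$ small, and finally $\delta$ small. The number $\alpha$ will be fixed in \eqref{critical}. It tends to $D^{-1}\log M$ as $\eps\to0$, and the earlier choices are uniform for $\alpha$ near this value. We write $\mu=e^{-\alpha}$.

\medskip
{\bf The solenoid:} Let $M$ be a large odd multiple of $13$. Let $T$ be the triangle wave on $\RR/\ZZ$ with $T(0)=0$, slope $1$ on $[-\frac14,\frac14]$ and slope $-1$ on $[\frac14,\frac34]$. Choose smooth functions $f$ and $b=(b_1,\dots,b_{D-1})$ on $\RR/\ZZ$, all vanishing near $0$, such that
\begin{itemize}
\item $|f'-T|\leq1/M$;
\item $0\leq b_2\leq1$, with $b_2=0$ where $T$ increases and $b_2=1$ where $T$ decreases, except within $1/M$ of the corners;
\item $|b_3+ib_4-(e^{2\pi iMq/13}-1)|\leq1/100$, and the other $b_j$ vanish.
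\end{itemize}
Put $c(q)=b(q)+\frac M{100}f'(q)e_1$. We claim
\begin{equation}\label{strands}
|c(q)-c(q')|\geq8/100\quad\text{if }q\neq q'\text{ and }Mq=Mq'\text{ in }\RR/\ZZ .
\end{equation}
If the first coordinate does not give this, then $|T(q)-T(q')|\leq10/M$. In that case either $|b_2(q)-b_2(q')|=1$, or $q'-q=j/M$ with $1\leq|j|\leq12$ and $b_3+ib_4$ separates the two points.

Let $\varphi\in C_c^\infty((0.2,0.3))$ have integral one. For $|z|\leq\frac12$, $q\in\RR/\ZZ$ and $y\in\RR^{D-1}$ consider
\begin{align*}
g_B&=(1+2\eps\varphi(z)f(q))\,dz^2+M^{2z}dq^2,\\
g_N&=g_B+\kappa^2\big|dy+\alpha y\,dz-\eps\varphi(z)e^{\alpha(1-z)}b(q)\,dz-C(z)e_1\,dq\big|^2,
\end{align*}
where $C(z)$ is supported in $0.3<|z|<0.4$. The gluing $(\frac12,q,y)\mapsto(-\frac12,Mq,y)$ is compatible with these metrics. The projection to the base $(z,q)$ is a Riemannian submersion, and the vector fields $e^{-\alpha z}\partial_{y_j}$ are Killing.

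Write $\xi_q=\eps p$ and $y=\eps Y$. On geodesics with $\xi_y=0$ and $\dot z>0$, the return map to $\Sigma=\{z=0\}$ has a $C^\infty$ limit as $\eps\to0$. The limiting equations are
\[
\frac{dq}{dz}=0,\qquad\frac{dp}{dz}=\varphi f',\qquad\frac{dY}{dz}=-\alpha Y+\varphi e^{\alpha(1-z)}b+C(z)M^{-2z}p\,e_1 .
\]
Choose $C(z)$ for $z>0$ so that the trajectory starting at $(q,p,Y)$ over $\Sigma$ reaches $z=\frac12$ at the position
\begin{equation}\label{half}
\mu^{-1/2}\big(c(q)+\mu Y+\tfrac M{100}p\,e_1\big).
\end{equation}
Choose $C(z)$ for $z<0$ so that its contribution cancels the one from $z>0$. The limiting return map is then
\begin{equation}\label{model}
(q,p,Y)\mapsto\big(Mq,\ (p+f'(q))/M,\ \mu Y+b(q)\big).
\end{equation}
Its bounded two-sided orbits have $|p|\leq1/M$ and $|Y|\leq3$. By \eqref{half}, at $z=\frac12$ they lie in the interior of the tube $U_{1/2}=\{|\mu^{1/2}Y-c(q)|\leq3/100\}$. By \eqref{strands} the gluing map is injective near this tube.

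Choose a smooth family of round tubes $U_z$ over the $q$-circle which equals $U_{1/2}$ for $z$ very near $\frac12$ and is a fixed large tube for slightly smaller $z$. We may arrange that all these orbits stay in the interior. Gluing gives a compact set $U$, with $g_N$ well defined near it.

This set embeds in $N=S^{D+1}$. Indeed, it is the mapping torus of an embedding $e$ of $S^1\times\overline B^{\,D-1}$ into itself. Let $\iota$ be the standard embedding of this solid torus in $\RR^D$. Along the core circle, the loop $d(\iota e)$ in $GL^+(D)$ is homotopic to the $M$-th power of $d\iota$, and hence to $d\iota$ since $M$ is odd. Circles in $\RR^D$ are unknotted and their framings are classified by this homotopy class. By isotopy extension, $\iota e=\Phi\iota$ for a diffeomorphism $\Phi$ of $\RR^D$ isotopic to the identity. The mapping torus of $\Phi$ is $S^1\times\RR^D\subset N$. We extend $g_N$ to $N$ arbitrarily.

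For small $\eps$, let $K_0\subset S^*N$ consist of the geodesics with $\xi_y=0$ which continue the bounded orbits of \eqref{model}. It lies over the interior of $U$. It is hyperbolic, because the linearized return map is block triangular, with diagonal blocks the hyperbolic derivative of the base map, $\mu I$ on $y$, and $\mu^{-1}I$ on $\xi_y$.

\begin{lemma}\label{isol}
The geodesics of $g_N$ which stay in $U$ for all time are those of $K_0$ and their reverses.
\end{lemma}

\begin{proof}
Lift $z$ to $\RR$. As $\eps\to0$, a limit of such geodesics lies in $\{y=0\}$, so it is a geodesic of the induced metric $dz^2+(M^{2z}+\kappa^2C(z)^2)dq^2$. For small $\kappa$ this is a surface of revolution with strictly increasing radius. Hence $z\to+\infty$ in at least one time direction. Along the limit, $\xi_y=-\kappa^2C(z)\dot q\,e_1$ and $e^{-\alpha z}\xi_y$ is constant. The zones where $C=0$ give $\xi_y\equiv0$, and the zones where $C\neq0$ then give $\dot q\equiv0$.

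For small $\eps$ we therefore have, after reversing if necessary, $\dot z$ close to $1$ at all times. As $\xi_y$ is bounded and proportional to $e^{\alpha z}$, it vanishes. At successive crossings of $\Sigma$ we have $|\xi_q'|\leq(|\xi_q|+C\eps)/M$, so $\xi_q=O(\eps)$. Thus the geodesic belongs to $K_0$.
\end{proof}

{\bf Reading words from positions:} Lift the base return map to a map $\widetilde F$ of the $(q,p)$-plane. Each sequence $(w_j)\in\{0,\dots,M-1\}^\ZZ$ determines a unique bounded solution of
\[
(q_{j+1},p_{j+1})=\widetilde F(q_j,p_j)-(w_j,0).
\]
Let $J(v)$ be the unstable expansion of $\widetilde F$ along a finite word $v$, which is defined up to a bounded factor. The intervals corresponding to the words of a given length tile an unstable curve, so $\sum_vJ(v)^{-1}\asymp1$. Hence there is an ergodic Gibbs measure $\nu$ with $\nu[v]\asymp J(v)^{-1}$. Its entropy $H$ depends only on $g_B$ and tends to $\log M$ as $\eps\to0$. We set
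\begin{equation}\label{critical}
\alpha=H/D,\qquad\theta=\mu^{D-1/2}.
\end{equation}
For small $\eps$, the map $\widetilde F$ contracts stable curves, and its inverse branches contract unstable curves, by factors less than $\theta$.

We now add a component $b_D=0$ and a corresponding coordinate $Y_D$, which will be realized in the next step. Choose finitely many smooth functions $0\leq\varphi_a\leq1$ on $\RR/\ZZ$, vanishing near $0$, such that for any two points at distance at least $1/(2M)$ some $\varphi_a$ is $1$ at one and $0$ at the other. Replace $b$ by $b+\sum_at_a\varphi_a$ with small $t_a\in\RR^D$, keeping $U$ fixed. The exact return map acts on $Y\in\RR^D$ by
\begin{equation}\label{Ymap}
Y\mapsto\mu Y+B_t(q,p).
\end{equation}
Here $B_t$ is affine in $t$, and $\partial B_t/\partial t_a$ is a scalar function which tends to $\varphi_a(q)$ in $C^1$ as $\eps\to0$.

Given a finite word $u$, place it in the positions $-|u|,\dots,-1$, put zeros elsewhere, and set
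\[
Y(u)=\sum_{j\geq1}\mu^{j-1}B_t(q_{-j},p_{-j}).
\]
Two words of equal length {\it split at depth $l$} if their last difference is in position $-l$.

\begin{lemma}\label{words}
For almost every small $t$ the following holds for all large $L$ and all $d\geq d(L,t)$. Put $m=Ld$ and $d_0=(2k+1)d$. There is a set $\WW$ of words of length $m$, each of the form $0^{d_0}\,v\,\frac{M-1}2\,0^{d_0}$, such that
\[
\#\WW\geq e^{(H-C/L)m},\qquad J(w)\leq e^{(H+C/L)m},\qquad|Y(w)-Y(w')|\geq\mu^{l+d}
\]
whenever $w,w'\in\WW$ split at depth $l$. The constant $C$ is independent of $L$ and $d$.
\end{lemma}

\begin{proof}
Let $u,u'$ split at depth $l$. At time $-l$ their $q$-coordinates are at least $1/(2M)$ apart, and we choose $\varphi_a$ separating them. At a time $-j$ with $j<l$ the two points lie on a nearly vertical stable curve, at distance $O(\theta^{l-j})$. These times contribute $o(1)\mu^{l-1}$, as $\eps\to0$, to the scalar $\partial(Y(u)-Y(u'))/\partial t_a$. The times with $j>l$ contribute at most $2\mu^l$. So this scalar has modulus at least $\mu^{l-1}/2$, and
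\begin{equation}\label{transv}
\operatorname{meas}\{t:|Y(u)-Y(u')|\leq\varrho\}\leq C(\varrho\mu^{-l})^D .
\end{equation}

Put $\beta=L^{-2}$. Keep only those $v$ all of whose suffixes $v'$ satisfy $|\log\nu[v']+H|v'||\leq\beta m$. By the Shannon--McMillan--Breiman theorem their total measure tends to $1$, and the corresponding $w$ satisfy the bound on $J(w)$. From now on we consider only these $w$ and their suffixes.

If $u$ is the suffix of $w$ of length $j$, then $|Y(w)-Y(u)|\leq C_1\mu^j$. Call distinct suffixes $u,u'$ of length $j$ neighbours if $|Y(u)-Y(u')|\leq(2C_1+1)\mu^j$. At most $Ce^{H(j-l)+2\beta m}$ suffixes split from $u$ at depth $l$. Since $\mu^D=e^{-H}$, \eqref{transv} shows that the integral in $t$ of the number of neighbours of $u$ is at most $Cme^{2\beta m}$.

By Markov's inequality and the Borel--Cantelli lemma, for almost every $t$ and all large $d$, half of the measure is carried by words none of whose suffixes of lengths $d,2d,\dots,Ld$ has more than $e^{3\beta m}$ neighbours. At each of these $L$ lengths, colour the suffixes of those words with at most $e^{3\beta m}+1$ colours so that neighbours have different colours. Let $\WW$ be the largest class of words with the same $L$ colours. It has the required size. If $w,w'\in\WW$ split at depth $l$, let $j$ be the least multiple of $d$ with $j\geq l$. Their suffixes of length $j$ are distinct and are not neighbours, so $|Y(w)-Y(w')|\geq\mu^j$.
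\end{proof}

We fix such a $t$.

\medskip
{\bf The last variable:} We add a coordinate $r=\delta\rho$, with $\rho=Y_D$, along which the unwanted geodesics of $N$ escape. Its dynamics is modelled on
\begin{equation}\label{ode}
\rho''=F(\rho)+\omega(z)G(\rho),
\end{equation}
where $\omega\geq0$ is a narrow $1$-periodic bump of integral one at $z=0.1$. We call a passage through $\supp\omega$ a kick. Take $F=\alpha^2\rho$ on $[-10,10]$, $F>0$ for $\rho>0$, $F\leq1$ for $\rho<0$, and $F=1$ for $|\rho|\geq20$.

Fix a smooth function $Z$ on $[-5,\infty)$, independent of $M$ and with only simple zeros. We require $Z>0$ for $\rho\leq-3$, $Z=\rho$ for $|\rho|\leq\frac12$ and for $\rho\geq4$, and $Z=\rho-2$ near $2$. Put $G=2\alpha\coth\alpha\,(Z-\rho)$ for $\rho\geq-5$. Extend $G$ to be positive for $\rho<-5$, no smaller than $2\alpha\coth\alpha\,(c-\rho)$ on $[-6,-5]$ for a fixed $c>0$, and equal to a large constant $G_*$ for $\rho\leq-6$.

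The bounded solutions of \eqref{ode} form a hyperbolic set. To see this, note first that they satisfy $\rho\leq4$ by convexity. The force is negative only in $[-20,4]$, so a solution with large velocity would pass $\rho=4$ in one time direction. This bounds $\rho'$, and then $\rho$, independently of $G_*$ and of the width of $\omega$.

Now let $\omega$ tend to a Dirac mass. For large $G_*$ the positions $\rho_j$ at the kicks lie in $[-6,4]$. A solution which reached $-10$ between kicks would do so with speed at least $8\alpha$, and could not return in time. Hence
\[
\rho_{j+1}+\rho_{j-1}=2\cosh\alpha\,\rho_j+\alpha^{-1}\sinh\alpha\,G(\rho_j).
\]
The right side is $2\cosh\alpha\,Z(\rho_j)$ for $\rho_j\geq-5$, and is at least $2c\cosh\alpha$ on $[-6,-5]$. For large $\alpha$ every $\rho_j$ is therefore close to a simple zero of $Z$. The cone criterion shows that the bounded solutions form a hyperbolic full shift on these zeros, with expansion at least $c\mu^{-1}$. This persists for narrow $\omega$, and under small perturbations which need not be periodic in $z$.

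Choose a smooth function $a\geq0$ on $N$ with zero set $U$. Let $\chi_1$ be a cutoff to a small neighbourhood of $U$, and let $\chi_2\in C_c^\infty((-20,20))$ equal $1$ on $[-10,10]$. Define $V_0(z,\rho)$ by $V_0(z,0)=0$ and
\[
\partial_\rho V_0=2(F+\omega G)-\partial_\rho(\alpha\rho\chi_2)^2,
\]
and put $V=\chi_1V_0+2(1-\chi_1)\rho$. For $|r|$ less than a small constant set
\[
g_0=(1+ra+\delta^2V)\,g_N+\Big(dr+\delta\chi_1\chi_2(\rho)\big(\alpha\rho-\varphi(z)e^{\alpha(1-z)}b_D(q)\big)dz\Big)^2 .
\]
For $|\rho|\geq20$ this has the form $dr^2+g_r$ with $\partial_rg_r>0$. Extend $g_r$ to a strictly increasing family on $(r_-,\infty)$, equal to $(r-r_-)^2g_{\rm round}$ near $r_-$ and to $(r+{\rm const})^2g_{\rm round}$ for large $r$. We obtain a smooth metric $g_0$ on $\RR^n$ which is Euclidean outside a ball.

\begin{proof}[Proof of Proposition \ref{geom}{\rm(i)}]
The function $r$ is convex along geodesics in $\{|\rho|\geq20\}$, and strictly so unless they are radial. Hence trapped geodesics have $\rho\leq20$. In $\{|\rho|\leq20\}$ Hamilton's equations give
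\[
\dot r=\xi_r+O(\delta),\qquad\dot\xi_r=\tfrac12a\,(1-\xi_r^2)+O(\delta+|\xi_r|).
\]
If $\xi_r\geq C_0\delta$ at some time, with $C_0$ large, then $\xi_r$ loses only $O(\delta)$ in crossing this zone and the geodesic escapes. By time reversal, trapped geodesics have $|\xi_r|\leq C_0\delta$. Just below $\rho=-20$ we have $\dot\xi_r\geq c(\delta+a)$, so $\rho$ is bounded on them, uniformly in $\delta$.

It follows that $\int a\,dt=O(\delta)$ over each unit time interval. By Lemma \ref{isol}, the $N$-components of trapped geodesics converge to $K_0$ or its reverse as $\delta\to0$. In particular they lie over the interior of $U$, where $a=0$.

There we use the variables $\rho$ and $\Pi=\xi_r/\delta$. As $\delta\to0$ the geodesic flow converges in $C^\infty$ to a skew product over the geodesic flow of $g_N$. Over $K_0$ the fibre equation is \eqref{ode}, up to terms of size $O(\eps+|t|)$, and it obeys the same a priori bounds. So the bounded orbits of the skew product form a hyperbolic set, and the same holds for $g_0$ when $\delta$ is small.

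The return map is coded by at most $CM$ symbols. Its unstable Jacobian grows by at least $cM\mu^{-D}\geq c'M^2$ per step, with constants independent of $M$. So $\Pr_K(s)<0$ for large $M$. Finally, escape is an open condition, so the trapped set of a $C^2$-small compactly supported perturbation lies near $K$. Structural stability completes the proof.
\end{proof}

{\bf A homoclinic geodesic:} We call the {\it linear region} the part of $U\times\{|\rho|\leq10\}$ where $\omega(z)=0$ or $|\rho|\leq\frac12$. There $V=0$, the metric $g_0$ is a Riemannian submersion over $g_B$, and $e^{-\alpha z}\xi_y$ and $e^{-\alpha z}\Pi$ are conserved. Geodesics with $\xi_y=0$ and $\Pi=0$ obey \eqref{Ymap}.

For $|\rho|\leq10$, equation \eqref{ode} reads $\rho'=-\alpha\rho+\Pi$, $\Pi'=\alpha\Pi+\omega G$. It has a homoclinic solution which passes one kick near $\rho=2$, where $G$ is constant, and all other kicks in $|\rho|\leq3\mu$. Its momentum $\Pi_0(z)$ equals $c_0e^{\alpha z}$ before that kick and $0$ after it.

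Near that kick $V=2\omega(z)(G(2)\rho+c_1)$ for a constant $c_1$. We replace $1+\delta^2V$ there by $\big(1+\frac12\delta^2V(1-\delta^2\Pi_0^2)^{-1/2}\big)^2$, using a cutoff. This changes $V$ by $O(\delta^2)$ and does not affect the preceding proof. Direct substitution shows that
\[
\psi=\delta\Pi_0(z)\,r+\int^z\Big(\sqrt{1-\delta^2\Pi_0^2}+\delta^2c_1\omega\Big)dz
\]
is now an exact solution of $|d\psi|_{g_0}=1$ near $q=0$.

Let $\Gamma$ be the gradient line of $\psi$ on which $q=0$, $y=0$, and $\rho\to0$ in the past. Let $x_*$ be its crossing of $\Sigma$ just before the large kick, so that $\rho(x_*)\approx2\mu^{1/10}$. Let $\OO$ be a small neighbourhood of $x_*$ in the linear region, contained in $\{\rho>\mu^{1/10}\}$. At all its other crossings of $\Sigma$, $\Gamma$ has $\rho\leq3\mu^{9/10}$.

\medskip
{\bf Merging the wavefronts:} We turn to part (ii). Take $\WW$ from Lemma \ref{words}, with $L$ large and $d\to\infty$. Constants below are independent of $d$.

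Let $\psi_*(z,r)$ be the solution of the eikonal equation, defined from $\OO$ through the large kick, which after the kick equals
\[
\delta c_0\mu^me^{\alpha z}r+\int^z\sqrt{1-\delta^2c_0^2\mu^{2m}e^{2\alpha z}}\,dz .
\]
With a suitable additive constant, $\psi_*=\psi+O(\mu^m)$ in $C^\infty$. Launch geodesics with covector $d\psi_*$ from the box
\[
Q=\{|q|\leq\mu^{d_0/2},\ |Y-Y(x_*)|\leq\mu^{d_0/2}\}\subset\Sigma .
\]
After the kick they have $p=0$ and $\xi_y=0$. They then stay in the linear region, with $\Pi=c_0e^{\alpha(z-m)}$ if $z$ is measured continuously. Since $t$ is small, they do not return to $\OO$ until $z$ is near $m$.

Their motion in the base is independent of $(y,r)$. It is the characteristic flow of
\[
\big|dS+\delta^2\Pi\,\varphi e^{\alpha(1-z)}b_D\,dz\big|_{g_B}^2=1-\delta^2\Pi^2 ,
\]
in which the factor $\varphi e^{\alpha(1-z)}$ is extended periodically. So the $j$-th return map before $z=m$ differs from $\widetilde F$ by $O(\delta^2\mu^j)$ in $C^\infty$, and it acts on $Y$ by \eqref{Ymap} with $B_t$ changed by $O(\mu^j)$ in $C^\infty$.

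Following the word $w$ carries an interval of the line $p=0$, contained in $|q|\leq C\theta^{d_0}$, onto a graph over a fixed interval around $q=0$. These geodesics therefore arrive in $\OO$ as gradient lines of a solution
\[
\psi_w=\delta c_0e^{\alpha z}r+S_w(z,q),\qquad\psi_w(x_*)=\psi(x_*),
\]
of the eikonal equation. The zero word gives $\psi$ itself. The graph transform contracts at the rate $\theta$ in each $C^j$ norm, so if $w,w'$ split at depth $l$,
\begin{equation}\label{close}
\|\psi_w-\psi_{w'}\|_{C^{k+1}}\leq C\theta^l,\qquad\|\psi_w-\psi_*\|_{C^{k+1}}\leq C(\theta^{d_0}+\mu^m).
\end{equation}
The length of such a geodesic from $x\in Q$ to $x'\in\OO$ is $\psi_w(x')-\psi_*(x)+L_w$ for a constant $L_w$. Put $\eta=\theta^m$ and choose $s_w\in[0,\eta)$ with
\begin{equation}\label{lattice}
\ell_w:=L_w+s_w\in\eta\,(\tfrac14+\ZZ).
\end{equation}

Fix a slab $S\subset\OO\cap B(x_*,\epsilon_0)$ around $\Gamma$, with bottom in $\{z=-\sigma\}$ and top in $\Sigma$. Let $\vartheta(z)$ be $0$ near $-\sigma$ and $1$ near $0$. In $S$ define
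\[
\Psi_w=\psi_w+\vartheta(z)(\psi_*-\psi_w+s_w),\qquad n_w=|d\Psi_w|^2_{g_0}.
\]
Then $n_w=1$ near both faces of $S$, and the gradient lines of $\Psi_w$ are geodesics of $n_wg_0$. They enter $S$ with covector $d\psi_w$ and leave with covector $d\psi_*$.

Take the geodesics launched from $Q$ which follow $w$ and return to $\Sigma$ with $|q|\leq2\mu^{d_0/2}$. Continue them from the bottom of $S$ along gradient lines of $\Psi_w$ instead, and let $E_w\subset S$ be the union of these lines. Because $w$ ends in $\frac{M-1}2\,0^{d_0}$, on arrival we have $|Y-Y(x_*)|\leq C\mu^{d_0}$ and $Y_2\geq c\mu^{d_0}$. Thus the sets $E_w$ converge to $\Gamma$ as $d\to\infty$, but stay at distance at least $c\mu^{d_0}$ from it.

\begin{lemma}\label{sep}
If $w,w'\in\WW$ split at depth $l$, then $\dist(E_w,E_{w'})\geq c\mu^{l+d}$.
\end{lemma}

\begin{proof}
Note that $d_0<l\leq m-d_0$. Let $(q,Y)$ and $(q',Y')$ be the points where two of the geodesics, before modification, return to $\Sigma$. We compare the series for $Y-Y'$ with the series for $Y(w)-Y(w')$.

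For $j\leq l-d$, the two base points at time $-j$ differ by $O(\theta^{l-j}+\theta^j|q-q'|)$, in either series. These terms contribute $O(\mu^{l-d}\theta^d+|q-q'|)$. For $j>l-d$, each base point is within $O(\mu^j)$ of the one used in $Y(w)$ or $Y(w')$. In this range the two series differ by $O(\mu^{2(l-d)})$. The initial positions contribute $O(\mu^m)$. Altogether
\[
\big|Y-Y'-(Y(w)-Y(w'))\big|\leq C\big(|q-q'|+\mu^{l+2d}\big).
\]
By Lemma \ref{words} the two points are at least $c\mu^{l+d}$ apart. By \eqref{close}, the gradient fields of $\psi_w$ and $\psi_{w'}$ differ by $O(\theta^l)=o(\mu^{l+d})$, and so do those of $\Psi_w$ and $\Psi_{w'}$. Gronwall's inequality carries the separation back to the bottom of $S$ and then forward through $S$.
\end{proof}

We now join the functions $n_w$. For each suffix $u$ of a word of $\WW$, of length $l\in[d_0,m]$, let $n_u=n_w$ for some $w\in\WW$ ending in $u$. Let $u^-$ be the suffix of $u$ of length $l-1$, with the convention $n_{u^-}=1$ if $l=d_0$. By Lemma \ref{sep} there are cutoffs $\chi_u$, equal to $1$ near the sets $E_w$ with $w$ ending in $u$ and supported within $c\mu^{l+d}/3$ of them, such that $\|\chi_u\|_{C^k}\leq C\mu^{-k(l+d)}$. For fixed $l$ their supports are disjoint. Put
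\[
n_*=1+\sum_{l=d_0}^m\ \sum_{|u|=l}\chi_u\,(n_u-n_{u^-}),\qquad g'=n_*\,g .
\]
Near $E_w$ the sum telescopes and $n_*=n_w$. Since $\theta=\mu^{k+1/2}$ and $d_0=(2k+1)d$, \eqref{close} gives
\[
\|n_*-1\|_{C^k}\leq C\sum_{l\geq d_0}\theta^l\mu^{-k(l+d)}+C\mu^{m-k(d_0+d)}\leq C\mu^{d/2},
\]
provided $L>k(2k+2)$. For large $d$ the support of $n_*-1$ misses $\Gamma$. Moreover all our geodesics avoid $\supp(g-g_0)$, because in $\OO$ they converge to $\Gamma$.

For $g'$, a geodesic launched from $Q$ with covector $d\psi_*$ and following $w\in\WW$ returns to $\Sigma$ with covector $d\psi_*$. Its length is $\ell_w+\psi_*(x')-\psi_*(x)$. The return map stretches a thin $q$-strip of $Q$ across $Q$ and maps it into the interior in the $Y$-directions. By Brouwer's theorem every periodic sequence of words is realized by an orbit, and by compactness so is every sequence. These orbits are trapped and hence hyperbolic by (i). Two orbits with the same sequence stay close for all time, so they coincide. As the $E_w$ are disjoint, we obtain a set $\Lambda$ satisfying (a) and (b) of Definition \ref{coh}.

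The hyperbolic splitting is uniformly continuous, uniformly over the metrics in (i). For large $d$ the unstable spaces over $Q$ are therefore all close, and they remain close along two returns with the same word. This gives (c). Discarding at most three quarters of $\WW$, we may assume that $\nu_w$ is constant modulo $4$. By \eqref{lattice}, (d) then holds for $1/h=2\pi j/\eta$ with $j$ in one residue class modulo $4$.

Apart from bounded factors at its two ends, the derivative along a return is a product of block triangular maps. The diagonal blocks are the base derivative, $\mu I_D$ and $\mu^{-1}I_D$. So the unstable Jacobian of a return is at most
\[
CJ(w)\mu^{-Dm}\leq Ce^{(2H+C/L)m}.
\]
There are at least $\frac14e^{(H-C/L)m}$ symbols, and each return takes time at least $m/2$. Hence $\Pr_\Lambda(1/2)\geq-C/L$. Taking $L$ and then $d$ large proves Proposition \ref{geom}. \qed

\section{Proof of Theorem \ref{T2}: the resonances}
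The horseshoe is a small part of the trapped set, and waves following other trapped geodesics could cancel its contribution. We show that this cannot happen for all nearby metrics at once.

\begin{proposition}\label{res}
Let $g$ be a smooth metric, Euclidean outside a ball, with a coherent horseshoe $\Lambda$. Suppose $\Pr_\Lambda(1/2)>-\gamma/8$, where $0<\gamma\leq1$. Let $\OO'$ be a neighbourhood of $Z_\Lambda$ and let $R_0>0$. Then there are smooth metrics, arbitrarily $C^k$-close to $g$ and equal to $g$ outside $\OO'$, with a resonance in $\{\Re\lambda>R_0,\ \Im\lambda\geq-\gamma\}$.
\end{proposition}

Write $P=-h^2\Delta_g/2$, $U(T)=e^{-iTP/h}$ and $\Pr=\Pr_\Lambda(1/2)$. We use the long-time WKB construction of Nonnenmacher--Zworski \cite[Proposition 4.1, \S5, \S7]{NZ1}. Its proof involves only the dynamics near the hyperbolic set at which the cutoffs are placed.

\begin{lemma}[\cite{NZ1}]\label{wkb}
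Let $\beta>0$. For large $T_1$, any microlocal cutoff $X$ to a sufficiently small neighbourhood of $\Lambda$ can be written as a finite sum $\sum_aA_a$ with the following property. Let $u$ be a Lagrangian state on a small piece of a weak unstable manifold of $\Lambda$, and let $N=O(\log(1/h))$. Then each term
\[
U(T_1)A_{a_N}\cdots U(T_1)A_{a_1}u
\]
is, modulo $O(h^\infty)$, a Lagrangian state on a piece of the propagated manifold. In one of finitely many charts its phase is bounded in $C^\infty$ and its amplitude has an expansion $\sum_jh^jb_j$. The term $b_0$ is obtained by transporting the principal symbol, and
\[
\|b_j\|_{C^l}\leq C_{jl}N^{l+3j}\,\varpi_{a_1\dots a_N},\qquad\sum_{a_1,\dots,a_N}\varpi_{a_1\dots a_N}\leq Ce^{(\Pr+\beta)NT_1}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{res}]
Suppose that no such metric exists in some $C^k$-neighbourhood of $g$.

The cross-section of $Z_\Lambda$ is totally disconnected. By compactness, a geodesic which crosses $S$ upwards within distance $\delta_1$ of $Z_\Lambda$ is therefore close in phase space to an orbit of $\Lambda$, uniformly as $\delta_1\to0$. It stays close until it has crossed $S$ again. Fix $\delta_1\ll\delta_0\ll1$. Choose a smooth $W\geq0$, supported in $S\cap\OO'$ and zero near $Z_\Lambda$, which is positive at the interior points of $S$ with $\delta_1\leq\dist(\cdot,Z_\Lambda)\leq\delta_0$. Then we have:
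\begin{quote}
$(*)$ A trajectory which starts near $\Lambda$ stays in an isolating neighbourhood of $\Lambda$ until it meets $\{W>0\}$. After one full crossing of $S$ it stays, until that time, in a neighbourhood of $\Lambda$ which shrinks with $\delta_1$.
\end{quote}

Fix a symbol $w_0$, and let $\gamma_0\subset\Lambda$ be the corresponding closed geodesic. Let $O_1,O_2\subset\OO'\setminus\supp W$ be small balls centred on $\gamma_0$, with disjoint closures. Let $u$ be a normalized Lagrangian state supported in $O_2$, on the local weak unstable manifold of $\gamma_0$. Let $v$ be one supported in $O_1$, on the local weak stable manifold. We take their principal symbols nonnegative, and positive at a point of $\gamma_0$.

The Laplacian of $g/(1+tW)$, conjugated to $L^2(g)$, gives the operator
\[
P_t=-\tfrac12h^2\dv\big((1+tW)\nabla\,\cdot\,\big)+h^2q_t ,
\]
where the function $q_t$ is holomorphic and bounded for $|t|\leq t_0\ll1$. For $\Im t\leq0$ the propagator $U_t(T)=e^{-iTP_t/h}$ has norm at most $e^{ChT}$. Let $\phi$ be an energy cutoff equal to $1$ near $1/2$. For $T=NT_1+T'$ with $0\leq T'<T_1$, set
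\[
m(t)=\big\langle\big(\phi(P)U_t(T_1)\big)^NU_t(T')u,v\big\rangle .
\]
We shall take $T=A\log(1/h)+O(1)$ with $A$ large. Then $m$ is bounded on the half-disc $\{|t|\leq t_0,\ \Im t\leq0\}$, continuous there, and holomorphic in its interior.

\medskip
{\bf Upper bound:} For real $t$ the energy $P_t$ is conserved. So, for $t_0$ small and a narrower cutoff $\phi_0$,
\[
m(t)=\langle U_t(T)\phi_0(P_t)u,v\rangle+O(h^\infty).
\]
Modulo $O(h^\infty)$, the states $u$ and $v$ are divergences of polynomially bounded vector fields supported in $O_2$ and $O_1$. We replace them by these divergences. Theorem \ref{T3} applies to the family $g/(1+tW)$, whose resolvents we denote by $R_t$. It bounds $\langle R_t(\pm\lambda)u,v\rangle$ polynomially for $|\Im\lambda|\leq\gamma/2$; here we use that the kernel of $R_t(-\lambda)$ is the conjugate of that of $R_t(\bar\lambda)$. Stone's formula gives
\[
m(t)=\frac1{\pi i}\int_0^\infty e^{-iTh\lambda^2/2}\phi_0(h^2\lambda^2/2)\big\langle(R_t(\lambda)-R_t(-\lambda))u,v\big\rangle\lambda\,d\lambda+O(h^\infty).
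\]
Using an almost analytic extension of $\phi_0$, move the contour to $\Im\lambda=-\gamma/2$. We get $|m(t)|\leq Ch^{-C_1}e^{-\gamma T/4}$, with $C_1$ independent of $A$. Fix $t_1>0$ so small that the diameter of the half-disc has harmonic measure at least $1/2$ at $-it_1$. The two-constants theorem gives, for large $A$,
\begin{equation}\label{upper}
|m(-it_1)|\leq Ch^{-C_1/2}e^{-\gamma T/8}.
\end{equation}

{\bf Localization to $\Lambda$:} Put $\UU=\phi(P)U_{-it_1}(T_1)$. The principal symbol of $P_{-it_1}$ is $\frac12(1-it_1W)|\xi|^2$. Apply the elliptic and propagation estimates \cite[Theorems E.33, E.47]{DZ} to $hD_T+P_{-it_1}$. They show that $\UU$ moves wavefront sets forward along the geodesic flow, and is $O(h^\infty)$ along trajectories which meet $\{W>0\}$.

Extend all neighbourhoods of $\Lambda$ homogeneously to the energies in $\supp\phi$. By $(*)$, for large $T_1$ there is a microlocal cutoff $X_1$, equal to $1$ near $\Lambda$, with $\UU X_1=X_1\UU X_1+O(h^\infty)$. Let $X$ be another cutoff equal to $1$ near $\Lambda$. We take its support so small that Lemma \ref{wkb} applies with $\beta=1/(2A)$, and that trajectories from it avoid $\supp W$ for time $T_1$. By $(*)$ and local maximality there is $N_0$ with
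\[
\UU^{N_0}(1-X)\,\UU^{N_0}X_1=O(h^\infty),
\]
also if further cutoffs are inserted between the factors.

Take $u$ and $v$ localized so near $\gamma_0$ that the first $N_0$ and the last $N_0$ steps take place where $X=1$. Then $X$ can be inserted at every step. Duhamel's formula gives $U_{-it_1}(T_1)X=U(T_1)X+O(h^\infty)$. By Lemma \ref{wkb} the propagated states lie on $S^*\RR^n$, so the factors $\phi(P)$ may be dropped. Therefore
\[
m(-it_1)=\big\langle(U(T_1)X)^NU(T')u,v\big\rangle+O(h^\infty).
\]

{\bf Lower bound:} The unstable Lagrangians in Lemma \ref{wkb} meet the weak stable manifold carrying $v$ cleanly, along orbit segments, with uniformly bounded geometry. Stationary phase in the $n-1$ transverse variables gives
\begin{equation}\label{vv}
m(-it_1)=h^{\frac{n-1}2}e^{i\Theta}\Big(\sum_\sigma a_\sigma e^{i\ell_\sigma/h}i^{-\nu_\sigma}+O\big(hT^Ce^{(\Pr+\beta)T}\big)\Big),
\end{equation}
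with $\Theta$ real. The sum runs over the homoclinic orbits of $\gamma_0$ which stay near $\Lambda$ and pass from the support of the symbol of $u$ to that of $v$ in time $T$. By local maximality they lie in $\Lambda$, where the cutoffs equal $1$.

The coefficient $a_\sigma$ is comparable to $(J^u_\sigma)^{-1/2}$ times the overlap of the two symbols along the orbit. In particular $a_\sigma\geq0$. Up to constants absorbed in $\Theta$, the action $\ell_\sigma$ is $\sum\ell_w$ and the Maslov index $\nu_\sigma$ is $\sum\nu_w$, both summed over the returns of $\sigma$. For the index this is (c) of Definition \ref{coh}. For the action it follows from (b): on the top face, the phase of $u$ minus $\psi$ is unchanged under backward iteration along $\Lambda$, so it equals its value at $\gamma_0$, and likewise for $v$.

Take $h$ in the sequence (d). Then all terms of the sum in \eqref{vv} are nonnegative. Consider the strings of symbols which begin and end with a fixed large number of copies of $w_0$, and whose length lies within a large constant of $A\log(1/h)$. By the Gibbs property on the full shift, their total weight $\sum(J^u_\sigma)^{-1/2}$ is at least $ch^{-A\Pr}$. By the pigeonhole principle we can choose $T=A\log(1/h)+O(1)$ with $\sum_\sigma a_\sigma\geq ce^{\Pr T}$. Since $he^{\beta T}=O(h^{1/2})$, the remainder in \eqref{vv} is negligible, and
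\[
|m(-it_1)|\geq ch^{\frac{n-1}2}e^{\Pr T}.
\]
This contradicts \eqref{upper} as $h\to0$, once $A(\Pr+\gamma/8)>(n-1+C_1)/2$.
\end{proof}

We can now prove Theorem \ref{T2}. Starting from $g_0$, we construct smooth metrics $g_j$ with $g_j-g_0$ compactly supported in $\OO\setminus\Gamma$. Given $g_{j-1}$ and $0<\epsilon_j<1/(8j)$, apply Proposition \ref{geom}(ii) and then Proposition \ref{res} with $\gamma=1/j$ and $R_0=j$. We obtain $g_j$ with
\[
\|g_j-g_{j-1}\|_{C^k}<\epsilon_j,\qquad\supp(g_j-g_{j-1})\Subset B(x_*,\epsilon_j)\setminus\Gamma,
\]
and with a resonance $\lambda_j'$ in $\{\Re\lambda>j,\ \Im\lambda\geq-1/j\}$.

Resonances are isolated eigenvalues of the complex scaled Laplacian \cite{SZ}. As an operator $H^2\to L^2$, this depends continuously on the metric in the $C^1$ topology. So there is $\epsilon_j'>0$ such that every $C^k$ metric within $\epsilon_j'$ of $g_j$, and equal to it outside $\OO$, has a resonance within $1/j$ of $\lambda_j'$.

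Choose the $\epsilon_j$ successively so that $\sum_{i>j}\epsilon_i<\epsilon_j'$ for all $j$ and $\sum_j\epsilon_j$ is small. Then $g_j$ converges in $C^k$ to a metric $g$ which is smooth away from $x_*$. Its trapped set is hyperbolic with $\Pr_K(s)<0$ by Proposition \ref{geom}(i). For every $j$ it has a resonance $\lambda_j$ with $\Re\lambda_j>j-1$ and $-2/j\leq\Im\lambda_j\leq0$. \qed

\section{Proof of Theorem \ref{T1}}
Let $g$ be the metric of Theorem \ref{T2}, and let $A_j$ be the leading Laurent coefficient of $R_g$ at $\lambda_j$. Its kernel is nonzero and is annihilated by $-\Delta_g-\lambda_j^2$ in each variable. Let $B$ be a closed ball not containing $x_*$. By unique continuation, $A_j$ does not vanish on the Fr\'echet space of smooth functions supported in $B$. Baire's theorem gives one such function $u_1$ with $A_ju_1\neq0$ for all $j$. By unique continuation again, $\chi A_ju_1\neq0$ for every $\chi\not\equiv0$.

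For $\Im\lambda>0$ the solution of \eqref{wave} satisfies
\[
\chi R_g(\lambda)u_1=\int_0^\infty e^{i\lambda t}\chi u(t)\,dt .
\]
If $E_\chi(t)=O(e^{-ct})$, the right side is holomorphic in $\Im\lambda>-c/2$. The left side has a pole at every $\lambda_j$, and $\Im\lambda_j\to0$. This is a contradiction. \qed

\end{document}
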